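\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\EWM}{E_{\mathrm{WM}}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\title[Generic finite time blow-up for wave maps]{Generic finite time blow-up for the energy critical 1-equivariant wave maps equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L71, 35B44}
\begin{document}

\begin{abstract}
We study finite energy, 1-equivariant wave maps from $\R^{2+1}$ to $\mathbb{S}^{2}$, and prove two theorems. First, in the topological class of the soliton $Q_{1}(r)=2\arctan(r)$, \emph{every} solution whose energy is slightly larger than that of $Q_{1}$ blows up in finite time, in at least one time direction. Second, without any restriction on the energy, there is an open and dense set of data whose solutions either scatter or blow up in finite time. Thus infinite time blow-up, infinite time relaxation and convergence to a soliton all occur only on a nowhere dense set, and in each sector where scattering is topologically impossible, a generic solution blows up in both time directions. Both theorems follow from an obstruction argument, based on an almost monotonicity formula for the momentum of the collapsing soliton.
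\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A map from $\R^{2+1}$ to $\mathbb{S}^{2}$ is called 1-equivariant (or co-rotational) if, in polar coordinates $(r,\vartheta)$, it has the form $(\cos\vartheta\sin u,\sin\vartheta\sin u,\cos u)$ with $u=u(t,r)$. It is a wave map when
\begin{equation}\label{wm}
-\partial_{tt}u+\partial_{rr}u+\frac{1}{r}\partial_{r}u=\frac{\sin(2u)}{2r^{2}}.
\end{equation}
We write $\vec u=(u,\partial_{t}u)$. The conserved energy
$$\EWM(\vec u)=\pi\int_{0}^{\infty}\Big((\partial_{t}u)^{2}+(\partial_{r}u)^{2}+\frac{\sin^{2}u}{r^{2}}\Big)r\,dr$$
is invariant under scaling. The finite energy data split into sectors $\cE_{\ell,m}$, $\ell,m\in\mathbb{Z}$, defined by $u(0)=\ell\pi$ and $u(\infty)=m\pi$. Each sector is an affine space over the Hilbert space $\cH$ with norm
\begin{equation}\label{Hnorm}
\|(f_{0},f_{1})\|_{\cH}^{2}=\int_{0}^{\infty}\Big(f_{1}^{2}+(\partial_{r}f_{0})^{2}+\frac{f_{0}^{2}}{r^{2}}\Big)r\,dr,
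\end{equation}
and we always use the resulting topology. The maximal interval of existence of a solution is denoted by $(T_{-},T_{+})$. The solution \emph{scatters} forward in time if $T_{+}=\infty$ and $\vec u(t)-(\ell\pi,0)-\vec u_{L}(t)\to0$ in $\cH$, where $u_{L}$ is a finite energy solution of
\begin{equation}\label{lin}
-\partial_{tt}u_{L}+\partial_{rr}u_{L}+\frac{1}{r}\partial_{r}u_{L}-\frac{u_{L}}{r^{2}}=0.
\end{equation}
This is possible only if $\ell=m$. In $\cE_{0,1}$ one has the Bogomol'nyi identity
\begin{equation}\label{bog}
\EWM(\vec u)=4\pi+\pi\ep^{2},\qquad \ep^{2}=\int_{0}^{\infty}\Big((\partial_{t}u)^{2}+\Big(\partial_{r}u-\frac{\sin u}{r}\Big)^{2}\Big)r\,dr,
\end{equation}
and $\ep=0$ exactly for the solitons $Q_{\la}(r)=2\arctan(\la r)$.

In each time direction, a solution scatters, blows up in finite time, or is global without scattering. In the last case it is asymptotically a sum of solitons and radiation \cite{dkmm,jl}. Pillai \cite{p1,p2} showed that this third class is very rich: the length scale of the soliton can tend to zero, tend to infinity, or oscillate, at a continuum of rates. We consider the problem of deciding which of these behaviors are typical. Our first theorem says that, near the soliton, blow-up cannot be avoided.

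\begin{theorem}\label{main1}
There exists $\ep_{0}>0$ such that every solution of \eqref{wm} in $\cE_{0,1}$ with
$$4\pi<\EWM(\vec u)<4\pi+\pi\ep_{0}^{2}$$
satisfies $T_{+}<\infty$ or $T_{-}>-\infty$.
\end{theorem}

The second theorem concerns data of arbitrary size.

\begin{theorem}\label{main2}
For all $\ell,m\in\mathbb{Z}$ there is an open and dense set $\mathcal{O}\subset\cE_{\ell,m}$ such that every solution of \eqref{wm} with data in $\mathcal{O}$, in each time direction, either scatters or blows up in finite time. If $\ell\neq m$, all these solutions blow up in finite time in both directions.
\end{theorem}

\noindent\emph{Remark} 1. Theorem \ref{main1} requires no regularity, decay or sign condition. Since data at rest give solutions which are even in $t$, every $(u_{0},0)\in\cE_{0,1}$ in the stated energy range leads to blow-up in both directions. An example is $u_{0}=Q_{1}+\delta f$, for any nonzero $f\in C_{c}^{\infty}((0,\infty))$ and any sufficiently small $\delta\neq0$, of either sign.

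\smallskip
\noindent\emph{Remark} 2. Bejenaru, Krieger and Tataru \cite{bkt} posed the problem of describing the length scale of solutions with small $\ep$. They listed four scenarios: finite time blow-up, infinite time blow-up, infinite time relaxation, and a scale that stays in a compact set. By Theorem \ref{main2}, the first is generic in the energy space, and the data for all the others, including the solutions of \cite{bkt,p1,p2}, form a nowhere dense set. By Theorem \ref{main1}, any non-static solution of the last three kinds has a singularity in its past.

\smallskip
\noindent\emph{Remark} 3. The perturbations used for Theorem \ref{main2} are smooth and compactly supported, but their support may be far from the origin. So the theorem does not exclude that relaxation is stable under well localized perturbations, as conjectured in \cite{bkt}. We do not claim that every blow-up solution is stable, and we obtain no blow-up rates. We do not know the largest admissible $\ep_{0}$ in Theorem \ref{main1}.

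\medskip
We now compare these results with earlier work. Finite time collapse of the soliton was observed numerically in \cite{pz,bct}, and Bizo\'n, Chmaj and Tabor \cite{bct} conjectured that large data blow up. Struwe \cite{struwe} proved that a singularity must bubble off a harmonic map, and C\^ote \cite{cote} proved that $Q_{1}$ is unstable in the energy space. Blow-up solutions were constructed by Krieger, Schlag and Tataru \cite{kst}, Rodnianski and Sterbenz \cite{rs} (in equivariance classes $k\geq4$), and Rapha\"el and Rodnianski \cite{rr}. Further rates and sharper asymptotics are in \cite{gk,jlr,kim,jeong}. The solutions of \cite{rs,rr} fill open sets in topologies stronger than that of the energy, and stability of solutions from \cite{kst} under sufficiently regular perturbations is proved in \cite{km,kms}. All these results concern data close to a specially prepared profile. In $\cE_{0,0}$, solutions with energy below $8\pi$ scatter \cite{ckls1}, and Rodriguez \cite{rod} showed that at energy $8\pi$ the only alternative is finite time blow-up. We are not aware of a result in the literature which shows that the set of blow-up data has an interior point in the energy space.

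Soliton resolution for \eqref{wm} was proved in $\cE_{0,1}$ below energy $12\pi$ in \cite{ckls1,ckls2}, and in general by Duyckaerts, Kenig, Martel and Merle \cite{dkmm} and Jendrej and Lawrie \cite{jl}. The last two papers also contain the rigidity statement closest to Theorem \ref{main1}: a solution which emits no radiation in either time direction is static. In Theorem \ref{main1} radiation is allowed in both directions. For recent work on multi-bubble solutions and on the role of the radiation for equivariant wave maps, see \cite{hk,kp,jyz}.

\section{Notation}
Subscripts $t,r$ denote derivatives. Integrals in $r$ without limits are over $(0,\infty)$, and $\|\cdot\|_{1}$ is the norm of $L^{1}(dr)$. We write $\|f\|_{\dot H^{1}_{e}}=\|(f,0)\|_{\cH}$, and $\|\cdot\|_{\cH(\rho)}$ for the norm \eqref{Hnorm} with the integral restricted to $r\leq\rho$. Note that $\sup_{r\leq\rho}|f_{0}|\leq\|(f_{0},f_{1})\|_{\cH(\rho)}$. The letter $C$, and the symbols $\lesssim$ and $O$, refer to absolute constants. The zero resonance of the operator linearized around $Q_{1}$ is
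$$\phi_{0}(r)=\sin Q_{1}(r)=\frac{2r}{1+r^{2}}.$$

We use the following standard facts about the Cauchy problem; see \cite{stz,ckls1,jl}.
\begin{itemize}
\item[(F1)] Equation \eqref{wm} is locally well-posed in $\cE_{\ell,m}$. If a solution exists on a compact interval, then so do the solutions with nearby data, and they depend continuously on the data. Smooth data give smooth solutions.
\item[(F2)] Let $\vec u(t_{0})=\vec{\tilde u}(t_{0})$ for $r<\rho$, and let $u$ exist on $[t_{0},t_{1}]$, where $t_{1}<t_{0}+\rho$. Then $\tilde u$ exists on $[t_{0},t_{1}]$, and $\tilde u=u$ for $t+r<t_{0}+\rho$. The same holds backward in time. (This combines finite speed of propagation with the fact that singularities form only at $r=0$.)
\item[(F3)] The set of data which scatter forward in time is open.
\end{itemize}
The next theorem is used only in Section \ref{sec:generic}.

\begin{theorem}[Soliton resolution, \cite{dkmm}, {\cite[Theorem 1]{jl}}]\label{sr}
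Let $u$ be a solution in $\cE_{\ell,m}$ with $T_{+}=\infty$. There are $N\geq0$, signs $\iota_{j}$, scales $\la_{j}(t)$ and a finite energy solution $u_{L}$ of \eqref{lin} such that, as $t\to\infty$,
$$\vec u(t)=\Big(\ell\pi+\sum_{j=1}^{N}\iota_{j}Q_{1/\la_{j}(t)},\,0\Big)+\vec u_{L}(t)+o_{\cH}(1),\qquad \la_{1}(t)\ll\dots\ll\la_{N}(t)\ll t.$$
\end{theorem}

\section{Overview of the proof}
This section is motivation only. The argument has two parts.

\medskip
\noindent\textbf{Part 1: A long lived solution near the soliton is almost static}

\smallskip
Write $u=Q_{1/\la(t)}+g$, and consider
$$Z(t,r)=\int_{0}^{r}\frac{\rho^{2}}{\la(t)^{2}+\rho^{2}}\,u_{t}(t,\rho)\,d\rho.$$
Up to a factor $2\la$, this is the truncated inner product of $u_{t}$ with the resonance. For a pure modulated soliton and $r\gg\la$ it is about $-2\la'\log(r/\la)$, so it is the momentum of the collapse. Formally,
$$Z_{t}\approx\frac{(\la')^{2}}{\la}+\text{(force exerted by the radiation)}.$$
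The term $(\la')^{2}/\la$ is present in the modulation equation of \cite{p1}, where it is a subleading error. For us it is the main term, because it has a sign. To leading order, the force is a multiple of $\partial_{r}u_{L}(t,0)$. This function belongs to $\dot H^{-1/2}(\R)$, so its integral against a cutoff to $|t|\lesssim R$ tends to zero as $R\to\infty$. If the solution exists for all $t\in\R$, the momentum should also tend to zero, on average, as $t\to\pm\infty$. This leaves no room for a positive term.

The remainder $g$ contributes quadratic terms of the same size as $(\la')^{2}/\la$, and without a sign. We find two explicit corrections to the momentum after which the whole quadratic part is coercive. Correcting a modulation parameter by a bilinear virial term is an idea used in \cite{j,jl2,jlr}. Our corrections are nonlocal, and contain two fewer derivatives than the virial. We also use the factorization of the linearized operator, as in \cite{rs,rr,bkt}.

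The resulting quadratic form is much weaker than the energy, and the main difficulty is to bound the cubic terms by it, with no additive error. For $r\geq\la$ we solve the equation sideways, with $r$ as the evolution variable, so that the radiation is controlled by its effect on the soliton. For $r\leq\la$ we prove an observability estimate at the level of $L^{2}$. Both devices are familiar from control theory for the wave equation. The outcome is Theorem \ref{rigid}, which implies Theorem \ref{main1}.

\medskip
\noindent\textbf{Part 2: A small incoming wave causes blow-up}

\smallskip
Theorem \ref{rigid} gives a blow-up criterion: a soliton which has existed for a long time, and is then disturbed, must collapse. The criterion is local in space and open in the energy topology. Given a global non-scattering solution, we add to its data a small wave packet which reaches the innermost soliton at a very late time. The packet is so thin that it crosses the radiation and the other solitons almost unchanged, and the criterion applies.

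\section{The rigidity estimate}\label{sec:rigid}
In this section $u$ is a solution in $\cE_{0,1}$, the number $\ep$ is defined by \eqref{bog}, and $0<\ep<\ep_{0}$. The absolute constant $\ep_{0}$ will be decreased finitely many times.

\begin{lemma}\label{mod}
There is a positive $C^{1}$ function $\la(t)$, with $\la(t)$ depending continuously on $u(t)$, such that $g=u-Q_{1/\la(t)}$ satisfies
\begin{equation}\label{orth}
\|g\|_{L^{\infty}}\leq\|g\|_{\dot H^{1}_{e}}\lesssim\ep,\qquad\int g\,\phi_{0}(r/\la)^{3}\,\frac{dr}{r}=0.
\end{equation}
\end{lemma}
\begin{proof}
This is standard. Fix $t$, choose $\nu$ with $u(t,\nu)=\pi/2$, and let $x=\log(r/\nu)$. Then $\gamma=u-Q_{1/\nu}$ vanishes at $x=0$ and solves
$$\partial_{x}\gamma=-\tanh(x)\gamma+O(\gamma^{2})+(ru_{r}-\sin u).$$
The last term has norm at most $\ep$ in $L^{2}(dx)$. For $x'$ between $0$ and $x$, the linear propagator is $\cosh x'/\cosh x\leq2e^{-|x-x'|}$. Young's inequality and a continuity argument give $\|\gamma\|_{\dot H^{1}_{e}}=\|\gamma\|_{H^{1}(dx)}\lesssim\ep$. The derivative of $\int(u-Q_{1/\la})\phi_{0}(r/\la)^{3}dr/r$ with respect to $\log\la$ is $\int\phi_{0}^{4}\,dr/r+O(\|u-Q_{1/\la}\|_{L^{\infty}})$. So this integral has a unique zero near $\nu$, it satisfies $|\log(\la/\nu)|\lesssim\ep$, and the implicit function theorem applies.
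\end{proof}

\subsection{Outline}
\textbf{Step 1, The equation for the momentum:} We write \eqref{wm} as a first order system for $g$ and $Z$.

\noindent\textbf{Step 2, The almost monotonicity formula:} We correct the momentum so that its derivative is coercive, apart from one cubic term.

\noindent\textbf{Step 3, Localization:} We integrate this formula over $|t|\lesssim R$.

\noindent\textbf{Step 4, The cubic term:} We bound the bad term by a small multiple of the coercive ones.

\noindent\textbf{Step 5, Summation over scales:} We show that the localization errors are small for most $R$. This gives the following result.

\begin{theorem}[Rigidity estimate]\label{rigid}
There exists $C_{0}>1$ such that, if $u$ exists on $[-T,T]$ and $\la(0)\leq R\leq T/C_{0}$, then
\begin{equation}\label{rigidest}
\int_{-R}^{R}\Big(\frac{\la'(t)^{2}}{\la(t)}+\int\frac{|g(t,r)|^{3}}{\la(t)^{2}+r^{2}}\,dr\Big)dt\leq\frac{C_{0}}{\log^{1/3}(T/R)}.
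\end{equation}
\end{theorem}

By (F1), $u$ is a limit on $[-T,T]$ of smooth solutions which equal $\pi$ for large $r$. The left side of \eqref{rigidest} is lower semicontinuous under this limit, since $(\la')^{2}/\la=4((\sqrt{\la})')^{2}$. So (replacing $R$ by $2R$ and enlarging $C_{0}$) it suffices to treat such smooth solutions, and we do so for the rest of the section.

\subsection{The equation for the momentum}
Let $Q=Q_{1/\la(t)}$, and
$$\phi=\sin Q=\frac{2\la r}{\la^{2}+r^{2}},\qquad c=\cos Q,\qquad\mu=\frac{1-c}{2}=\frac{r^{2}}{\la^{2}+r^{2}}.$$
On these functions $\partial_{t}$ acts as $-(\la'/\la)r\partial_{r}$. We will repeatedly use
\begin{equation}\label{ids}
r\phi_{r}=c\phi,\qquad rc_{r}=-\phi^{2},\qquad r\mu_{r}=(1+c)\mu=\frac{\phi^{2}}{2},\qquad r\phi=2\la\mu.
\end{equation}
Define $Z=\int_{0}^{r}\mu u_{t}\,d\rho$. As $r\to0$ we have $g=O(r)$ and $Z=O(r^{4})$. For large $r$, $g=O(1/r)$ and $Z$ is independent of $r$. Here the constants depend on $u$; these facts serve only to justify the integrations by parts below.

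\begin{lemma}
We have
\begin{align}
g_{t}&=\frac{Z_{r}}{\mu}+\frac{\la'}{\la}\phi,\label{geq}\\
Z_{t}&=\mu\Big(g_{r}-\frac{cg}{r}\Big)-\frac{\la'}{\la}(1+c)Z+S,\label{Zeq}
\end{align}
where $S(t,r)=\int_{0}^{r}s(t,\rho)\,d\rho$ and
\begin{equation}\label{sdef}
s=\frac{c\phi^{2}}{\la r}\sin^{2}g+\frac{\mu(1-2\phi^{2})}{r^{2}}(g-\sin g\cos g)-\frac{\la'}{\la}\frac{\phi^{2}Z}{r}.
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{geq} is immediate. Subtracting the equation for $Q$ from \eqref{wm} gives
$$u_{tt}=g_{rr}+\frac{g_{r}}{r}-\frac{\cos(2Q)}{r^{2}}g+\frac{\sin(2Q)\sin^{2}g+\cos(2Q)(g-\sin g\cos g)}{r^{2}}.$$
Multiply by $\mu$. By \eqref{ids}, the linear terms become $\partial_{r}\big(\mu(g_{r}-cg/r)\big)$, and the nonlinear terms become the first two terms of $s$. Finally,
$$\int_{0}^{r}\mu_{t}u_{t}\,d\rho=-\frac{\la'}{\la}\int_{0}^{r}(1+c)Z_{\rho}\,d\rho=-\frac{\la'}{\la}\Big((1+c)Z+\int_{0}^{r}\phi^{2}Z\,\frac{d\rho}{\rho}\Big).\qedhere$$
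\end{proof}

In terms of $P=\mu g$, the same system reads
\begin{equation}\label{side}
Z_{r}=P_{t}+F_{1},\qquad P_{r}+\frac{P}{r}=Z_{t}+F_{2}-S,
\end{equation}
where
\begin{equation}\label{Fdef}
F_{1}=\frac{\la'}{\la}\Big(\frac{\phi^{2}g}{2}-\mu\phi\Big),\qquad F_{2}=\frac{\phi^{2}g}{r}+\frac{\la'}{\la}(1+c)Z.
\end{equation}
With $g_{-}=\max(-g,0)$, we define the following functions of $t$:
$$D_{1}=\la\int\frac{Z^{2}}{r^{3}}dr,\quad D_{2}=\frac{1}{\la}\int\frac{\phi^{2}g^{2}}{r}dr,\quad D=D_{1}+D_{2},\quad K=\int\frac{\mu|g|^{3}}{r^{2}}dr,\quad K_{-}=\int\frac{\mu g_{-}^{3}}{r^{2}}dr.$$
Their time integrals are invariant under scaling.

Finally, let $H=\int_{0}^{r}g\phi^{3}\,d\rho/\rho$. By \eqref{orth}, $H(t,\infty)=0$. We differentiate $H$ using \eqref{geq}, and integrate by parts using $\phi^{3}/(\mu r)=2\la\phi^{2}/r^{2}$ and $\partial_{r}(\phi^{2}/r^{2})=-4\mu\phi^{2}/r^{3}$. This gives
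\begin{equation}\label{Ht}
H_{t}=\frac{2\la\phi^{2}Z}{r^{2}}+\int_{0}^{r}e\,d\rho,\qquad e=\frac{8\la\mu\phi^{2}Z}{r^{3}}+\frac{\la'}{\la}\,\frac{\phi^{4}-3cg\phi^{3}}{r},\qquad\int e\,dr=0.
\end{equation}

\begin{lemma}\label{basic}
We have
$$\frac{(\la')^{2}}{\la}\lesssim D_{1},\qquad\la(D+K)\lesssim\ep^{2},\qquad|\la'|\lesssim\ep,\qquad\|s\|_{1}\lesssim D+K,\qquad\int(F_{1}^{2}+F_{2}^{2})\,dr\lesssim D.$$
\end{lemma}
\begin{proof}
By scaling, assume that $\la=1$ at the time considered. The identity $\int e\,dr=0$ gives $|\la'|\lesssim\int\mu\phi^{2}|Z|r^{-3}dr\lesssim D_{1}^{1/2}$. Hardy's inequality and $\mu\leq r/2$ give $D_{1}\leq\int\mu^{2}u_{t}^{2}\,dr/r\leq\ep^{2}$, while $D_{2}+K\lesssim\ep^{2}$ by \eqref{orth}. This proves the first three bounds. The fourth follows from \eqref{sdef} and $\int\phi^{2}|Z|\,dr/r\lesssim D_{1}^{1/2}$. For the last, $\int F_{1}^{2}dr\lesssim(\la')^{2}\int\phi^{2}dr\lesssim D_{1}$, and $\int F_{2}^{2}dr\lesssim D_{2}+(\la')^{2}D_{1}$ because $\phi^{2}\lesssim r$ and $(1+c)^{2}\lesssim r^{-3}$.
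\end{proof}

\subsection{The almost monotonicity formula}
Let $S_{\infty}(t)=\int s\,dr$. By \eqref{Zeq}, this is the time derivative of the total momentum $Z(t,\infty)$.

\begin{proposition}\label{mono}
There are an absolute constant $c_{0}>0$ and a function $B(t)$ such that
$$B'+S_{\infty}\geq c_{0}(D+K)-2K_{-},\qquad|B|\lesssim\ep\sqrt{\la D}.$$
\end{proposition}
\begin{proof}
If $\|\gamma\|_{L^{2}(dr/r)}\lesssim\ep$, then the Cauchy--Schwarz inequality and $r\phi\leq2\la$ give
\begin{equation}\label{err1}
\int\phi|Z\gamma|\,\frac{dr}{r}\lesssim\ep\sqrt{\la D_{1}}.
\end{equation}
Since $|S|\leq\|s\|_{1}$, Lemma \ref{basic} then gives
\begin{equation}\label{err2}
\frac{|\la'|}{\la}\int\phi|Z\gamma|\,\frac{dr}{r}+\int\phi|S\gamma|\,\frac{dr}{r}\lesssim\ep(D+K).
\end{equation}

\emph{The first correction.} Let $B_{1}=\int\phi Zg\,dr/r$. We differentiate, and use \eqref{err2} with $\gamma=g$ for the terms coming from $\phi_{t}$ and from the last two terms of \eqref{Zeq}. Since $\phi/(r\mu)=2\la/r^{2}$ and $\phi\mu/r=\phi^{2}/(2\la)$, we obtain
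\begin{align*}
B_{1}'&=2\la\int\frac{ZZ_{r}}{r^{2}}dr+\frac{\la'}{\la}\int\frac{\phi^{2}Z}{r}dr+\int\frac{\phi^{2}}{2\la}\Big(gg_{r}-\frac{cg^{2}}{r}\Big)dr+O(\ep(D+K))\\
&=2D_{1}+\frac{\la'}{\la}\int\frac{\phi^{2}Z}{r}dr-\int\frac{c\phi^{2}g^{2}}{\la r}dr+O(\ep(D+K)).
\end{align*}
The two integrals on the last line cancel the quadratic part of $S_{\infty}$ exactly. The terms $c\phi^{2}(\sin^{2}g-g^{2})/(\la r)$ and $2\mu\phi^{2}(g-\sin g\cos g)/r^{2}$ from \eqref{sdef} have integrals $O(\ep D_{2})$. Also $g-\sin g\cos g\geq\frac12|g|^{3}-2g_{-}^{3}$ for small $g$. Therefore
\begin{equation}\label{B1}
B_{1}'+S_{\infty}\geq2D_{1}+\tfrac12K-2K_{-}-C\ep(D+K).
\end{equation}

\emph{The second correction.} Let $\gamma=H/\phi^{3}$. In the variable $x=\log(r/\la)$ we have $\phi=1/\cosh x$. We use the definition of $H$ for $x\leq0$, and $H=-\int_{r}^{\infty}g\phi^{3}d\rho/\rho$ for $x\geq0$. In both cases $|\gamma|\leq8e^{-3|\cdot|}*|g|$, so $\|\gamma\|_{L^{2}(dr/r)}+\|\gamma\|_{L^{\infty}}\lesssim\ep$. Define
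$$B_{2}=-2\int\phi Z\gamma\,\frac{dr}{r}=-2\int\frac{ZH}{r\phi^{2}}\,dr.$$
The derivative of $\phi^{-2}$ and the last two terms of \eqref{Zeq} are again covered by \eqref{err2}. Since $g_{r}-cg/r=\phi\,\partial_{r}(g/\phi)$, the first term of \eqref{Zeq} contributes
$$-\frac{1}{\la}\int H\,\partial_{r}\Big(\frac{g}{\phi}\Big)dr=\frac{1}{\la}\int H_{r}\,\frac{g}{\phi}\,dr=D_{2}.$$
The first term of $H_{t}$ in \eqref{Ht} contributes $-4D_{1}$. For the remaining term, $A=\int_{0}^{r}e\,d\rho=-\int_{r}^{\infty}e\,d\rho$, we rescale so that $\la=1$. Then
$$|e|\lesssim r|Z|+|\la'|r^{2}\quad(r\leq1),\qquad|e|\lesssim\frac{|Z|+|\la'|}{r^{5}}+\frac{|\la'g|}{r^{4}}\quad(r\geq1).$$
By Hardy's inequality,
$$\int\frac{rA^{2}}{\phi^{4}}dr\lesssim\int_{0}^{1}\frac{A^{2}}{r^{3}}dr+\int_{1}^{\infty}r^{5}A^{2}dr\lesssim\int_{0}^{1}\frac{e^{2}}{r}dr+\int_{1}^{\infty}r^{7}e^{2}dr\lesssim D_{1}+(\la')^{2}\lesssim D_{1}.$$
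So $\int|ZA|/(r\phi^{2})\,dr\lesssim D_{1}$ by Cauchy--Schwarz. In total, for some absolute $C_{*}\geq1$,
\begin{equation}\label{B2}
B_{2}'\geq D_{2}-C_{*}D_{1}-C\ep(D+K).
\end{equation}
The proposition follows from \eqref{err1}, \eqref{B1} and \eqref{B2}, with $B=B_{1}+B_{2}/C_{*}$.
\end{proof}

\subsection{Localization}
In this subsection and the next we assume that
\begin{equation}\label{Rass}
u\text{ exists on }[-4R,4R],\qquad\la(0)\leq R.
\end{equation}
Since $|\la'|\lesssim\ep$, we have $\la\leq2R$ on this interval. Define
$$\cI(R)=\int_{-R}^{R}(D+K)\,dt,\qquad a(R)=\int_{-2R}^{2R}\int\frac{|g|}{(R+r)^{2}}\,dr\,dt,\qquad b(R)=\sup_{|t|\leq2R}\frac{\la(t)}{R}.$$
Note that $a(R)\lesssim\ep$ and $b(R)\leq2$.

\begin{lemma}\label{loc}
We have
$$\cI(R)\lesssim\int_{-2R}^{2R}K_{-}\,dt+\ep\,\cI(2R)+a(R)+\sqrt{b(R)}.$$
\end{lemma}
\begin{proof}
Let $\theta(t)=\theta_{0}(t/R)$, where $0\leq\theta_{0}\in C_{c}^{\infty}((-2,2))$ equals $1$ on $[-1,1]$. Let $\eta(r)=R^{-1}\eta_{0}(r/R)$, where $0\leq\eta_{0}\in C_{c}^{\infty}((1,2))$ has integral $1$. Set
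$$X=\frac{\ep}{R}\int_{-2R}^{2R}\sqrt{\la D}\,dt\leq2\ep\sqrt{b(R)\cI(2R)}\leq\ep\,\cI(2R)+b(R).$$
We integrate Proposition \ref{mono} against $\theta$. Since $|\int\theta B'dt|\lesssim X$, it suffices to prove
\begin{equation}\label{Sinf}
\Big|\int\theta S_{\infty}\,dt\Big|\lesssim X+a(R)+\sqrt{b(R)}.
\end{equation}
By \eqref{Zeq},
$$S_{\infty}=\int\eta\Big(Z_{t}-\mu\Big(g_{r}-\frac{cg}{r}\Big)+\frac{\la'}{\la}(1+c)Z+\int_{r}^{\infty}s\,d\rho\Big)dr.$$
After an integration by parts in $r$, the second term contributes $O(a(R))$ to \eqref{Sinf}. Since $R\geq\la/2$, the third and fourth terms are bounded by
$$C\int_{R}^{\infty}\Big(\frac{g^{2}}{r^{2}}+\frac{\la|\la'Z|}{r^{3}}\Big)dr\lesssim\int\frac{|g|}{(R+r)^{2}}dr+\frac{\ep}{R}\sqrt{\la D},$$
so they contribute $O(a(R)+X)$.

For the first term, we write $Z$ as a time derivative. We have $\la^{-1}\int_{0}^{r}\mu\phi\,d\rho=\Lambda(r/\la)$, where
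$$0\leq\Lambda(y)=\int_{0}^{y}\frac{2z^{3}\,dz}{(1+z^{2})^{2}}\lesssim\sqrt{y}.$$
So the first equation of \eqref{side}, together with $|\la'|\lesssim\sqrt{\la D}$, gives
$$Z=Y_{t}+O(\ep\sqrt{\la D}),\qquad Y=\int_{0}^{r}P\,d\rho-\int_{0}^{\la(t)}\Lambda(r/\nu)\,d\nu,\qquad|Y|\lesssim\int_{0}^{r}|g|\,d\rho+\sqrt{r\la}.$$
Hence $\iint\theta\eta Z_{t}\,dr\,dt=\iint\theta''\eta Y\,dr\,dt+O(X)=O(a(R)+\sqrt{b(R)}+X)$.
\end{proof}

\subsection{The cubic term}
We start with the region $r\geq\la(t)$. The first lemma uses the fact that only the negative part of $g$ has to be estimated.

\begin{lemma}\label{cone}
For $|\tau|\leq4R$, let $\Omega_{\tau}=\{(t,r):|t|\leq4R,\ r\geq|t-\tau|,\ r\geq\la(t)\}$. Then
$$\iint_{\Omega_{\tau}}\frac{g_{-}^{2}}{r^{2}}\,dr\,dt\lesssim\ep.$$
\end{lemma}
\begin{proof}
On $\Omega_{\tau}$ we have $r\geq\la(\tau)-C\ep r$, so $r\geq\la(\tau)/2$. Let $r_{*}=\la(\tau)/\ep$. The part $r\leq r_{*}$ contributes $O(\ep^{2}\log(2/\ep))$.

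For $r\geq\la(t)$ we have $\pi/2\leq Q<\pi$. If also $g<0$, then $\pi/2-C\ep\leq u\leq\pi-|g|$. Thus $g_{-}\leq2|\sin u|$ on $\Omega_{\tau}$. For $|\kappa|<1$, let $\Gamma_{\kappa}$ be the spacelike curve $\{t=\tau+\kappa r,\ r\geq r_{*},\ |t|\leq4R\}$. The energy flux through it is
$$\pi\int_{\Gamma_{\kappa}}\Big(u_{t}^{2}+u_{r}^{2}+2\kappa u_{t}u_{r}+\frac{\sin^{2}u}{r^{2}}\Big)r\,dr\geq\pi\int_{\Gamma_{\kappa}}\sin^{2}u\,\frac{dr}{r}.$$
This curve lies in the domain of determinacy of $\{t=\tau,\ r\geq(1-|\kappa|)r_{*}\}$. So the flux is at most the energy of $u$ on that set, which by \eqref{bog} and \eqref{orth} is at most $C\ep^{2}+C\min(1,\ep^{2}(1-|\kappa|)^{-2})$. Since $dt\,dr=r\,d\kappa\,dr$, integration in $\kappa$ finishes the proof.
\end{proof}

Next we solve \eqref{side} sideways. The sources $F_{1},F_{2}$ are controlled in $L^{2}_{t}$, whereas $S$ is controlled in $L^{1}_{t}$, so we separate them.

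\begin{lemma}\label{split}
For $r_{1}>0$, let $\Delta=\{r\geq r_{1},\ |t|+r\leq4R\}$. On $\Delta$ we can write $P=P_{1}+P_{2}$, where
\begin{align}
|P_{2}(t,r)|&\leq\int_{|\tau-t|\leq r}\|s(\tau)\|_{1}\,d\tau,\label{P2}\\
\iint_{\Delta}\frac{P_{1}^{2}}{(\la+r)^{2}}\,dr\,dt&\leq C\,\cI(4R)+o(1)\qquad\text{as }r_{1}\to0.\label{P1}
\end{align}
\end{lemma}
\begin{proof}
Let $(P_{2},Z_{2})$ solve
$$\partial_{r}Z_{2}=\partial_{t}P_{2},\qquad\partial_{r}P_{2}+\frac{P_{2}}{r}=\partial_{t}Z_{2}-S,\qquad P_{2}=Z_{2}=0\text{ at }r=r_{1}.$$
This is a linear hyperbolic system with evolution variable $r$, and $\Delta$ is the domain of determinacy of its side $r=r_{1}$.

Fix $(t_{*},r_{*})\in\Delta$, and set
$$\Sigma(t,r)=\int_{t_{*}}^{t}S(\tau,r)\,d\tau,\qquad W_{\pm}=P_{2}\pm(Z_{2}-\Sigma),\qquad k(r)=\int_{|\tau-t_{*}|\leq r_{*}}|s(\tau,r)|\,d\tau.$$
Then $(\partial_{r}\mp\partial_{t})W_{\pm}=-P_{2}/r\mp\Sigma_{r}$, that is,
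$$(\partial_{r}\mp\partial_{t})(\sqrt{r}\,W_{\pm})=-\frac{W_{\mp}}{2\sqrt{r}}\mp\sqrt{r}\,\Sigma_{r}.$$
Let $M(r)$ be the maximum of $|W_{+}|$ and $|W_{-}|$ over $|t-t_{*}|\leq r_{*}-r$. On this set $|\Sigma_{r}|\leq k(r)$, and $M(r_{1})\leq\int_{0}^{r_{1}}k\,d\rho$. Integration along characteristics gives
$$\sqrt{r}M(r)\leq M_{1}(r):=\sqrt{r_{1}}M(r_{1})+\int_{r_{1}}^{r}\Big(\frac{M}{2\sqrt{\rho}}+\sqrt{\rho}\,k\Big)d\rho.$$
It follows that $(M_{1}/\sqrt{r})'\leq k$. Hence $|P_{2}(t_{*},r_{*})|\leq M(r_{*})\leq\int_{0}^{r_{*}}k\,d\rho$, which proves \eqref{P2}.

The pair $(P_{1},Z_{1})=(P-P_{2},Z-Z_{2})$ solves \eqref{side} without the term $S$. With $\sigma=(\la(t)+r)^{-1}$, this gives
$$\partial_{r}\Big(\frac{\sigma}{2}(P_{1}^{2}+Z_{1}^{2})\Big)-\partial_{t}(\sigma P_{1}Z_{1})=-\frac{\sigma^{2}}{2}(P_{1}^{2}+Z_{1}^{2})+\la'\sigma^{2}P_{1}Z_{1}-\frac{\sigma P_{1}^{2}}{r}+\sigma(P_{1}F_{2}+Z_{1}F_{1}).$$
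The right side is at most $-\frac14\sigma^{2}(P_{1}^{2}+Z_{1}^{2})+C(F_{1}^{2}+F_{2}^{2})$. Integrate over $\Delta$. The outward flux through the two characteristic sides is nonnegative. On $r=r_{1}$ we have $(P_{1},Z_{1})=(P,Z)$, so the flux there tends to zero with $r_{1}$. Now \eqref{P1} follows from Lemma \ref{basic}.
\end{proof}

For the region $r\leq\la(t)$ we use the following local estimate, which is proved in the appendix.

\begin{lemma}\label{inner}
There exist $r_{0}\in(0,\frac14)$, $\tau_{0}\in(0,1]$ and $\delta_{1}>0$ with the following property. Let $u$ be a smooth solution on $[0,\tau_{0}]$ with $\sup_{t}\|\vec u(t)-(Q_{1},0)\|_{\cH}\leq\delta\leq\delta_{1}$. Then $h=u-Q_{1}$ satisfies
$$\int_{0}^{\tau_{0}}\int_{0}^{r_{0}}|h|^{3}\,dr\,dt\lesssim\delta\int_{0}^{\tau_{0}}\int_{r_{0}}^{2r_{0}}h^{2}\,dr\,dt.$$
\end{lemma}

\begin{proposition}\label{cubic}
Under \eqref{Rass}, we have $\int_{-2R}^{2R}K_{-}\,dt\lesssim\ep\,\cI(4R)+a(R)$.
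\end{proposition}
\begin{proof}
We divide the integral of $\mu g_{-}^{3}/r^{2}=g_{-}^{2}|P|/r^{2}$ into three regions.

\textbf{Region 1:} $r\geq2R$. The contribution is $O(a(R))$.

\textbf{Region 2:} $\la(t)\leq r\leq2R$. For small $r_{1}$ this region lies in $\Delta$, and at each point $|P|\leq2|P_{1}|$ or $|P|\leq2|P_{2}|$. In the first case, since $\mu\geq1/2$, the integrand is at most $C\ep P_{1}^{2}/(\la+r)^{2}$, and \eqref{P1} applies. By \eqref{P2}, Fubini's theorem, and Lemmas \ref{cone} and \ref{basic}, the second case contributes at most
$$2\int_{-4R}^{4R}\|s(\tau)\|_{1}\iint_{\Omega_{\tau}}\frac{g_{-}^{2}}{r^{2}}\,dr\,dt\,d\tau\lesssim\ep\,\cI(4R).$$
We then let $r_{1}\to0$.

\textbf{Region 3:} $r\leq\la(t)$. Cover $[-2R,2R]$ by consecutive intervals $J=[t_{i},t_{i}+\tau_{0}\la(t_{i})]$ with $|t_{i}|\leq2R$. They have disjoint interiors and lie in $[-4R,4R]$. Fix one, and rescale so that $\la(t_{i})=1$. By Lemma \ref{basic}, $\beta=\sup_{J}|\la-1|$ satisfies $\beta\lesssim\ep$ and $\beta^{2}\lesssim\int_{J}D\,dt$. So Lemma \ref{inner} applies with $\delta=C\ep$, and $|h-g|\lesssim\beta$. We obtain
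$$\int_{J}\int_{0}^{r_{0}}|g|^{3}\,dr\,dt\lesssim\beta^{3}+\ep\beta^{2}+\ep\int_{J}\int_{r_{0}}^{2r_{0}}g^{2}\,dr\,dt\lesssim\ep\int_{J}D\,dt.$$
Also $\int_{r_{0}}^{\la}|g|^{3}dr\lesssim\ep D_{2}$, and $\mu/r^{2}\lesssim1$. Summing over $J$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
By Lemma \ref{loc} and Proposition \ref{cubic}, whenever \eqref{Rass} holds,
\begin{equation}\label{iter}
\cI(R)\leq C\ep\,\cI(4R)+C\big(a(R)+\sqrt{b(R)}\big).
\end{equation}

We first deduce a uniform bound, by the absorption argument of \cite{simon}. Let $\cI(t_{0},\rho)$ be the integral of $D+K$ over $|t-t_{0}|\leq\rho$, and let
$$\mathcal{M}=\sup\{\cI(t_{0},\rho):[t_{0}-8\rho,t_{0}+8\rho]\subset[-T,T]\}.$$
This is finite by Lemma \ref{basic}. Take an admissible pair $(t_{0},\rho)$. If $\la(t_{0})>\rho$, then $\la\geq\rho/2$ for $|t-t_{0}|\leq\rho$, and Lemma \ref{basic} gives $\cI(t_{0},\rho)\lesssim\ep^{2}$. Otherwise \eqref{iter}, translated in time, gives $\cI(t_{0},\rho)\leq C\ep\,\cI(t_{0},4\rho)+C$. The interval $|t-t_{0}|\leq4\rho$ is the union of eight admissible intervals of radius $\rho/2$. So $\mathcal{M}\leq8C\ep\mathcal{M}+C$, and $\mathcal{M}\lesssim1$.

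Now let $R$ be as in the theorem, let $R_{j}=4^{j}R$, and let $n$ be the largest integer with $8R_{n}\leq T$. Then $n$ is comparable to $\log(T/R)$, and $\cI(R_{n})\lesssim1$. We claim that
\begin{equation}\label{sum}
\sum_{j=0}^{n-1}\big(a(R_{j})^{3}+b(R_{j})\big)\lesssim1.
\end{equation}
By H\"older's inequality,
$$a(R_{j})^{3}\lesssim\int_{-2R_{j}}^{2R_{j}}\int\frac{R_{j}|g|^{3}}{(R_{j}+r)^{3}}\,dr\,dt.$$
If $|t|\leq2R_{j}$, then $R_{j}\geq\la(t)/2$. The sum of $R_{j}(R_{j}+r)^{-3}$ over all such $j$ is $O((\la^{2}+r^{2})^{-1})$. Therefore $\sum a(R_{j})^{3}\lesssim\cI(R_{n})$.

Next, let $d_{0}$ be the integral of $D$ over $|t|\leq2R_{0}$, and for $i\geq1$ let $d_{i}$ be its integral over $2R_{i-1}<|t|\leq2R_{i}$. Since $|(\sqrt{\la})'|\lesssim\sqrt{D}$ and $\la(0)\leq R$, the Cauchy--Schwarz inequality gives
$$\sqrt{b(R_{j})}\lesssim2^{-j}+\sum_{i=0}^{j}2^{i-j}\sqrt{d_{i}}.$$
By Young's inequality, $\sum b(R_{j})\lesssim1+\cI(R_{n})$. This proves \eqref{sum}.

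Finally, we may assume that $C\ep\leq1/2$ in \eqref{iter}. Summing \eqref{iter} over $R_{0},\dots,R_{n-1}$, and using \eqref{sum} and H\"older's inequality, we get
$$n\,\cI(R)\leq\sum_{j=0}^{n-1}\cI(R_{j})\leq\cI(R_{n})+C\sum_{j=0}^{n-1}\Big(a(R_{j})+\sqrt{b(R_{j})}\Big)\lesssim n^{2/3}.$$
By Lemma \ref{basic}, the left side of \eqref{rigidest} is $O(\cI(R))$. This completes the proof.\qed

\section{Proof of Theorem \ref{main1}, and a blow-up criterion}
Suppose that a solution as in Theorem \ref{main1} exists for all $t\in\R$. Take $R=\la(0)$ and let $T\to\infty$ in Theorem \ref{rigid}. Then $\la'=0$ and $g=0$ on $[-R,R]$. So $u$ is a static soliton and $\EWM(\vec u)=4\pi$, a contradiction. This proves Theorem \ref{main1}.

We now localize Theorem \ref{rigid}. We use the following remark. A pair $(f_{0},f_{1})$ given on $r\leq\rho$ has an extension with
\begin{equation}\label{ext}
\|(f_{0},f_{1})\|_{\cH}\lesssim\|(f_{0},f_{1})\|_{\cH(\rho)}.
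\end{equation}
Indeed, extend $f_{1}$ by zero, and let $f_{0}$ be affine on $[\rho,2\rho]$ and zero for $r\geq2\rho$.

\begin{proposition}\label{crit}
There exist $\delta_{0},C_{1}>0$ with the following property. Let $L\geq C_{1}$, and let $u$ be a finite energy solution on $[-2L,0]$ such that
\begin{gather}
\|\vec u(-2L)-(Q_{1},0)\|_{\cH(3L)}<\delta_{0},\qquad|u(0,1)-\tfrac{\pi}{2}|<\tfrac12,\label{c1}\\
\int_{-1}^{0}\int_{0}^{20}|u(t,r)-u(t-1,r)|^{3}\,dr\,dt>\frac{C_{1}}{\log^{1/3}L}.\label{c2}
\end{gather}
Then $T_{+}\leq L$.
\end{proposition}
\begin{proof}
Suppose that $T_{+}>L$. By \eqref{ext}, there is a solution $\hat u$ in $\cE_{0,1}$, with $\ep\lesssim\delta_{0}$, whose data at time $-2L$ agree with those of $u$ for $r\leq3L$. By (F2), $\hat u$ exists on $[-2L,L/2]$ and equals $u$ for $t+r<L$. By \eqref{c2} it is not static, so $0<\ep<\ep_{0}$ if $\delta_{0}$ is small. Let $\la$ and $g$ be associated to $\hat u$. The second condition in \eqref{c1} gives $\la(0)\in[\frac12,2]$, so $\la$ is comparable to $1$ on $[-2,2]$. For $-1\leq t\leq0$ and $r\leq20$,
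$$|u(t,r)-u(t-1,r)|\leq|g(t,r)|+|g(t-1,r)|+C\int_{-2}^{0}|\la'|\,d\tau.$$
Since $|\la'|\lesssim\ep$, the cube of the last term is $O(\int_{-2}^{0}(\la')^{2}d\tau)$. So Theorem \ref{rigid}, with $R=2$ and $T=L/2$, bounds the left side of \eqref{c2} by $C\log^{-1/3}L$. This is a contradiction if $C_{1}$ is large.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec:generic}
Let $\mathcal{S}\subset\cE_{\ell,m}$ be the set of data which scatter forward in time, and let $\mathcal{B}$ be the \emph{interior} of the set of data with $T_{+}<\infty$.

\begin{proposition}\label{dense}
If $u$ has $T_{+}=\infty$ and does not scatter forward in time, then $\vec u(0)\in\overline{\mathcal{B}}$.
\end{proposition}

This implies the theorem. Indeed, a nonempty open set disjoint from $\mathcal{S}$ either lies in $\mathcal{B}$, or contains a datum as in Proposition \ref{dense} and hence meets $\mathcal{B}$. So $\mathcal{S}\cup\mathcal{B}$ is dense, and it is open by (F3). We let $\mathcal{O}$ be its intersection with the corresponding set for negative times. If $\ell\neq m$, then $\mathcal{S}$ is empty.

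\begin{proof}[Proof of Proposition \ref{dense}]
\textbf{Step 1, Rescaling around the innermost soliton:} We have $N\geq1$ in Theorem \ref{sr}. By the symmetries $u\mapsto\pm u+j\pi$, we may assume that $\ell=0$ and $\iota_{1}=1$. For large integers $n$, let
$$u_{n}(t,r)=u\big(n+\la_{1}(n)t,\ \la_{1}(n)r\big),\qquad T_{n}=n/\la_{1}(n)\to\infty.$$
The original initial time corresponds to $t=-T_{n}$. Since $\|\vec u_{L}(t)\|_{\cH(t/2)}\to0$ as $t\to\infty$, Theorem \ref{sr} shows that $\|\vec u_{n}(0)-(Q_{1},0)\|_{\cH(\rho)}\to0$ for each $\rho$. By \eqref{ext}, (F1) and (F2), it follows that
\begin{equation}\label{conv}
\sup_{|t|\leq\rho}\|\vec u_{n}(t)-(Q_{1},0)\|_{\cH(\rho)}\to0\qquad\text{for each }\rho>0.
\end{equation}

\textbf{Step 2, The perturbation:} Fix $f\in C_{c}^{\infty}((10,11))$ with $0\leq f\leq1$ and $f=1$ on $[\frac{41}{4},\frac{43}{4}]$. Let $\delta>0$ be small, and then choose $L\geq C_{1}$ with $C_{1}\log^{-1/3}L<\delta^{3}/200$. For $T_{n}>2L$, let $\tilde u_{n}$ be the solution with
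$$\vec{\tilde u}_{n}(-T_{n})=\vec u_{n}(-T_{n})+\frac{\delta}{\sqrt{r}}\big(f(r-T_{n}),f'(r-T_{n})\big).$$
The perturbation has norm $O(\delta)$ in $\cH$. By (F2), $\tilde u_{n}$ exists on $[-T_{n},0]$, and $w=\sqrt{r}(\tilde u_{n}-u_{n})$ vanishes for $t+r\leq10$. Thus $r\geq10+|t|$ on the support of $w$. Moreover,
$$w_{tt}-w_{rr}=\frac{V(t,r)}{r^{2}}w,\qquad|V|\leq\frac54.$$
The function $z=w-\delta f(t+r)$ has zero data at $t=-T_{n}$. For $p>0$ and $-T_{n}\leq t_{0}\leq0$, let
$$\Pi=\{-T_{n}\leq t\leq t_{0},\ 10\leq t+r\leq10+p\}.$$
The integral of $r^{-2}$ over $\Pi$ is at most $p/(10+|t_{0}|)$. The backward characteristic triangle of a point of $\Pi$ meets the support of $w$ only inside $\Pi$. So d'Alembert's formula gives
\begin{equation}\label{dal}
\sup_{\Pi}|z|\leq\frac58\,\frac{p}{10+|t_{0}|}\Big(\delta+\sup_{\Pi}|z|\Big).
\end{equation}

\textbf{Step 3, Verification of the criterion:} First take $p=L$ and $t_{0}=-2L$ in \eqref{dal}. This gives $|w|\leq2\delta$ on $\Pi$. Integrating $Vw/r^{2}$ along characteristics, we get $|z_{t}\pm z_{r}|\lesssim\delta/L$ for $t=-2L$ and $r\leq3L$. Hence
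$$\|\vec{\tilde u}_{n}(-2L)-\vec u_{n}(-2L)\|_{\cH(3L)}^{2}\lesssim\int_{2L}^{3L}\Big(w_{t}^{2}+w_{r}^{2}+\frac{w^{2}}{r^{2}}\Big)(-2L,r)\,dr\lesssim\delta^{2},$$
uniformly in $L$ and $n$. Also $\tilde u_{n}(0,1)=u_{n}(0,1)$. By \eqref{conv}, $\tilde u_{n}$ satisfies \eqref{c1} if $\delta$ is small and $n$ is large.

Next take $p=1$ and $t_{0}=0$ in \eqref{dal}, which gives $|z|\leq\delta/15$ on $\Pi$. If $-1\leq t\leq0$ and $\frac{41}{4}\leq t+r\leq\frac{43}{4}$, then $r\leq12$, and therefore
$$\tilde u_{n}(t,r)\geq u_{n}(t,r)+\frac{\delta}{4},\qquad\tilde u_{n}(t-1,r)=u_{n}(t-1,r).$$
By \eqref{conv}, the left side of \eqref{c2} for $\tilde u_{n}$ is at least $\delta^{3}/128-o(1)$. So \eqref{c2} holds for large $n$.

Fix such an $n$. The inequalities \eqref{c1} and \eqref{c2} are strict. By (F1) on $[-T_{n},0]$, they hold for all solutions whose data at time $-T_{n}$ are close enough to $\vec{\tilde u}_{n}(-T_{n})$. By Proposition \ref{crit}, all these solutions blow up in finite time. Undoing the scaling, which is an isometry of $\cH$, we have found a point of $\mathcal{B}$ at distance $O(\delta)$ from $\vec u(0)$. Since $\delta$ is arbitrarily small, the proof is complete.
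\end{proof}

\appendix
\section{Proof of Lemma \ref{inner}}
We work with radial functions on $\R^{4}$, and write
$$\Box=\partial_{tt}-\Delta,\qquad\|U[t]\|_{(0)}=\|(U,U_{t})(t)\|_{L^{2}\times\dot H^{-1}},\qquad\|U[t]\|_{(1)}=\|(U,U_{t})(t)\|_{\dot H^{1}\times L^{2}}.$$
We need three linear estimates for solutions of $\Box U=F$ on an interval $[0,T_{1}]$. The first is the Strichartz estimate \cite{kt}
\begin{equation}\label{str}
\|U\|_{L^{2}L^{8}}\lesssim\|U[0]\|_{(1)}+\|F\|_{L^{1}L^{2}}.
\end{equation}

The second is a radial Strichartz estimate (compare \cite{ster}):
\begin{equation}\label{rad}
\|U\|_{L^{3}L^{3}}^{3}\lesssim\big(\|U[0]\|_{(0)}+\|F\|_{L^{1}\dot H^{-1}}\big)^{2}\big(\|U[0]\|_{(1)}+\|F\|_{L^{1}L^{2}}\big).
\end{equation}
To prove it, let $f$ be radial with Fourier support in $|\xi|\sim1$. Then $e^{it|\nabla|}f(r)$ is a multiple of $\int e^{it\xi}\frac{J_{1}(r\xi)}{r\xi}\hat f(\xi)\xi^{3}d\xi$. By the Hausdorff--Young inequality, its $L^{3}_{t}$ norm is $O((1+r)^{-3/2}\|f\|_{L^{2}})$, and $(1+r)^{-3/2}\in L^{3}(\R^{4})$. By scaling and summation over the Littlewood--Paley pieces $f_{j}$ of a general radial $f$,
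$$\|e^{it|\nabla|}f\|_{L^{3}L^{3}}\lesssim\sum_{j}2^{j/3}\|f_{j}\|_{L^{2}}\lesssim\|f\|_{L^{2}}^{2/3}\|f\|_{\dot H^{1}}^{1/3}.$$
Duhamel's formula and H\"older's inequality now give \eqref{rad}.

The third estimate holds for one large absolute constant $T_{1}$, which we fix from then on: if $U(t)$ is supported in $|x|\leq2$ for all $t\in[0,T_{1}]$, then
\begin{equation}\label{obs}
\sup_{t}\|U[t]\|_{(0)}\lesssim\|F\|_{L^{1}\dot H^{-1}}.
\end{equation}
Indeed, let $U_{0}$ be the free wave with data $U[0]$, so that $\|(U-U_{0})[t]\|_{(0)}\leq\|F\|_{L^{1}\dot H^{-1}}$. Let $\chi_{1}$ be a smooth cutoff supported in $|x|\leq3$ and equal to $1$ for $|x|\leq2$. By Hardy's inequality, multiplication by $\chi_{1}$ is bounded on $\dot H^{\pm1}(\R^{4})$. Inside the light cone, the fundamental solution is a multiple of $(t^{2}-|x|^{2})^{-3/2}$. For $t=T_{1}\geq10$ and $|x|\leq6$, this function and its derivatives are $O(T_{1}^{-3})$. So $\|\chi_{1}U_{0}[T_{1}]\|_{(0)}\lesssim T_{1}^{-3}\|U[0]\|_{(0)}$. Since $(1-\chi_{1})U=0$, we get
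$$\|U[0]\|_{(0)}=\|U_{0}[T_{1}]\|_{(0)}\leq CT_{1}^{-3}\|U[0]\|_{(0)}+C\|F\|_{L^{1}\dot H^{-1}},$$
which implies \eqref{obs} if $T_{1}$ is large.

We turn to the lemma. Let $r_{0}\leq1/T_{1}$ be small, let $\tau_{0}=r_{0}T_{1}$, and set $U(t,x)=h(r_{0}t,r_{0}|x|)/|x|$ for $0\leq t\leq T_{1}$. Then $\|U[t]\|_{(1)}\lesssim\delta$. We have
$$\big|\tfrac12\sin(2Q_{1}+2h)-\tfrac12\sin(2Q_{1})-h\big|\leq4(\phi_{0}^{2}+h^{2})|h|$$
and $\phi_{0}(r)^{2}\leq2r$. So
$$\Box U=WU,\qquad|W|\lesssim\frac{r_{0}}{|x|}+U^{2}.$$
Hardy's inequality and the embeddings $\dot H^{1}\subset L^{4}$ and $L^{4/3}\subset\dot H^{-1}$ give, for any $\psi$,
\begin{equation}\label{Wb}
\|W\psi\|_{L^{2}}\lesssim(r_{0}+\|U\|_{L^{8}}^{2})\|\psi\|_{\dot H^{1}},\qquad\|W\psi\|_{\dot H^{-1}}\lesssim(r_{0}+\|U\|_{L^{8}}^{2})\|\psi\|_{L^{2}}.
\end{equation}
By \eqref{str}, \eqref{Wb} and a continuity argument, $\|U\|_{L^{2}L^{8}}\lesssim\delta$ if $\delta_{1}$ is small.

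Let $\chi$ be a smooth radial cutoff supported in $|x|\leq2$ and equal to $1$ for $|x|\leq1$. Then $\tilde U=\chi U$ solves
$$\Box\tilde U=F:=W\tilde U-2\operatorname{div}(U\nabla\chi)+U\Delta\chi.$$
Let $\omega$ be the norm of $U$ in $L^{2}([0,T_{1}]\times\{1\leq|x|\leq2\})$. By \eqref{Wb},
$$\|F\|_{L^{1}L^{2}}\lesssim\delta,\qquad\|F\|_{L^{1}\dot H^{-1}}\lesssim(r_{0}+\delta^{2})\sup_{t}\|\tilde U[t]\|_{(0)}+\omega.$$
The constants so far do not depend on $r_{0}$. We fix $r_{0}$ and $\delta_{1}$ so small that \eqref{obs}, applied to $\tilde U$, yields $\sup_{t}\|\tilde U[t]\|_{(0)}+\|F\|_{L^{1}\dot H^{-1}}\lesssim\omega$. Then \eqref{rad} gives $\|\tilde U\|_{L^{3}L^{3}}^{3}\lesssim\delta\omega^{2}$. Written in terms of $h$, this implies the estimate of Lemma \ref{inner}.\qed

\begin{thebibliography}{99}
\bibitem{bkt} I. Bejenaru, J. Krieger, D. Tataru, \emph{A codimension two stable manifold of near soliton equivariant wave maps}. Anal. PDE 6 (2013), 829--857.

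\bibitem{bct} P. Bizo\'n, T. Chmaj, Z. Tabor, \emph{Formation of singularities for equivariant $(2+1)$-dimensional wave maps into the 2-sphere}. Nonlinearity 14 (2001), 1041--1053.

\bibitem{cote} R. C\^ote, \emph{Instability of nonconstant harmonic maps for the $(1+2)$-dimensional equivariant wave map system}. Int. Math. Res. Not. (2005), no. 57, 3525--3549.

\bibitem{ckls1} R. C\^ote, C. Kenig, A. Lawrie, W. Schlag, \emph{Characterization of large energy solutions of the equivariant wave map problem: I}. Amer. J. Math. 137 (2015), 139--207.

\bibitem{ckls2} R. C\^ote, C. Kenig, A. Lawrie, W. Schlag, \emph{Characterization of large energy solutions of the equivariant wave map problem: II}. Amer. J. Math. 137 (2015), 209--250.

\bibitem{dkmm} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}. Comm. Math. Phys. 391 (2022), 779--871.

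\bibitem{gk} C. Gao, J. Krieger, \emph{Optimal polynomial blow up range for critical wave maps}. Commun. Pure Appl. Anal. 14 (2015), 1705--1741.

\bibitem{hk} S. Hwang, K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}. arXiv:2603.01793.

\bibitem{j} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}. Amer. J. Math. 141 (2019), 55--118.

\bibitem{jl2} J. Jendrej, A. Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}. Invent. Math. 213 (2018), 1249--1325.

\bibitem{jl} J. Jendrej, A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}. J. Amer. Math. Soc. 38 (2025); arXiv:2106.10738.

\bibitem{jlr} J. Jendrej, A. Lawrie, C. Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}. arXiv:1908.08512.

\bibitem{jyz} J. Jendrej, Y. Yin, L. Zhao, \emph{Nonexistence of blow-up solutions with smooth radiation for energy-critical equivariant wave maps}. arXiv:2607.04952.

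\bibitem{jeong} U. Jeong, \emph{Quantized slow blow-up dynamics for the energy-critical corotational wave maps problem}. arXiv:2312.16452.

\bibitem{kt} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}. Amer. J. Math. 120 (1998), 955--980.

\bibitem{kim} K. Kim, \emph{Sharp universal rate for stable blow-up of corotational wave maps}. arXiv:2202.11150.

\bibitem{km} J. Krieger, S. Miao, \emph{On the stability of blowup solutions for the critical corotational wave-map problem}. Duke Math. J. 169 (2020), 435--532.

\bibitem{kms} J. Krieger, S. Miao, W. Schlag, \emph{A stability theory beyond the co-rotational setting for critical wave maps blow up}. arXiv:2009.08843.

\bibitem{kp} J. Krieger, J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}. arXiv:2602.22825.

\bibitem{kst} J. Krieger, W. Schlag, D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}. Invent. Math. 171 (2008), 543--615.

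\bibitem{pz} B. Piette, W. Zakrzewski, \emph{Shrinking of solitons in the $(2+1)$-dimensional $S^{2}$ sigma model}. Nonlinearity 9 (1996), 897--910.

\bibitem{p1} M. Pillai, \emph{Infinite time blow-up solutions to the energy critical wave maps equation}. arXiv:1905.00167.

\bibitem{p2} M. Pillai, \emph{Global, non-scattering solutions to the energy critical wave maps equation}. arXiv:2010.08086.

\bibitem{rr} P. Rapha\"el, I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}. Publ. Math. Inst. Hautes \'Etudes Sci. 115 (2012), 1--122.

\bibitem{rs} I. Rodnianski, J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}. Ann. of Math. 172 (2010), 187--242.

\bibitem{rod} C. Rodriguez, \emph{Threshold dynamics for corotational wave maps}. arXiv:1809.01745.

\bibitem{stz} J. Shatah, A. Tahvildar-Zadeh, \emph{On the Cauchy problem for equivariant wave maps}. Comm. Pure Appl. Math. 47 (1994), 719--754.

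\bibitem{simon} L. Simon, \emph{Schauder estimates by scaling}. Calc. Var. Partial Differential Equations 5 (1997), 391--407.

\bibitem{ster} J. Sterbenz, \emph{Angular regularity and Strichartz estimates for the wave equation}. Int. Math. Res. Not. (2005), no. 4, 187--231.

\bibitem{struwe} M. Struwe, \emph{Equivariant wave maps in two space dimensions}. Comm. Pure Appl. Math. 56 (2003), 815--823.
\end{thebibliography}
\end{document}
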